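\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\X}{\mathsf X}
\newcommand{\Y}{\mathsf Y}
\newcommand{\Z}{\mathsf Z}
\newcommand{\Co}{\mathsf C}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathrm d}
\newcommand{\de}{\,\mathrm d}
\newcommand{\h}{\mathsf h}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Bc}{\overline B}
\newcommand{\RCD}{{\rm RCD}}
\newcommand{\CAT}{{\rm CAT}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

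\begin{document}
\title{Regularity of harmonic maps from $\RCD(K,N)$ spaces into large balls of $\CAT(\kappa)$ spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that energy minimizing maps from an $\RCD(K,N)$ space into a closed ball of radius $\pi/2$ in a $\CAT(1)$ space are locally Lipschitz if $N\le6$. This fails for $N=7$. For balls of any radius less than $\pi$, and of any radius at all if the target is proper and simply connected, we prove $\varepsilon$-regularity and Lipschitz continuity outside a closed set of codimension greater than two. On non-collapsed spaces the singular set has codimension at least $3$, and at least $7$ for radius $\pi/2$. Both bounds are optimal. We also obtain a sharp Bochner-Eells-Sampson inequality.
\end{abstract}
\tableofcontents

\section{Introduction}
We study energy minimizing harmonic maps $u:\Omega\subset\X\to\Y$, where $\X$ is an $\RCD(K,N)$ space and $\Y$ is a $\CAT(\kappa)$ space. These conditions express a lower Ricci bound and an upper dimension bound on the domain, and an upper sectional bound on the target. In the smooth case these are the curvature bounds needed to extract gradient estimates from the Bochner-Eells-Sampson formula.

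For $\kappa=0$, local Lipschitz continuity was proved in \cite{ZZ18} on Alexandrov spaces and in \cite{Gig23,MS22} on $\RCD$ spaces. Extensions to heat flows and to non-minimizing maps, still for $\kappa=0$, are in \cite{HZZ26,HW26}. For $\kappa>0$ we rescale to $\kappa=1$. Following \cite{Ser95,ZZZ19} for smooth domains and the H\"older estimates of \cite{GGZZ26}, Gennaioli \cite{Gen26} proved that $u$ is locally Lipschitz provided that
\[
u(\Omega)\subset B_\rho(o),\qquad\rho<\pi/2 .
\]
For larger $\rho$ singularities occur. The map $x\mapsto(x/|x|,0)$ from $\R^7$ to a closed hemisphere of $\mathbb S^7$ is minimizing \cite{JK83}, and so is $x\mapsto x/|x|$ from $\R^3$ to $\mathbb S^2$ \cite{BCL86}. Between smooth manifolds the singular set has codimension at least $3$ \cite{SU82}, and at least $7$ if the target is a closed hemisphere \cite{SU84,GS85}. Partial regularity is also known for maps from Alexandrov spaces to compact manifolds \cite{Lin97,GJZ19}. On an $\RCD$ space one has neither the usual monotonicity formula nor the local coordinates in which comparison maps are built, and we know of no partial regularity theorem in that setting.

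Our results concern the range $\rho\ge\pi/2$. Throughout, $2\le N<\infty$, $\Omega$ is open and $r_0:=\min\{1,\operatorname{diam}(\X)/10\}$. We write $|\dd u|$ and $|\dd u|_{\rm HS}$ for the operator and Hilbert-Schmidt norms of the differential. The set $\Sing u$ is the complement in $\Omega$ of the largest open set on which $u$ has a locally Lipschitz representative. A negative bound on its dimension means that it is empty.

\begin{theorem}\label{thm:hemi}
Let $(\X,\dd,\m)$ be an $\RCD(K,N)$ space, let $\Y$ be a $\CAT(1)$ space, and let $u:\Omega\to\Y$ be harmonic, with $\Omega$ connected and $u(\Omega)\subset\Bc_{\pi/2}(o)$.
\begin{enumerate}
\item[(i)] If $N\le6$, then $u$ is locally Lipschitz. Moreover $|\dd u|\le C(K)/r$ a.e.\ in $B_r(x)$ whenever $B_{2r}(x)\Subset\Omega$ and $r\le r_0$.
\item[(ii)] For any $N$, the map $u$ is locally Lipschitz unless $\dd_\Y(u,o)=\pi/2$ a.e. In all cases
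\[
\dim_\Hs\Sing u\le N-p_N,\qquad p_N:=2+\frac{2(N+\sqrt{2N})}{N-1}>4 .
\]
\item[(iii)] If $\X$ is non-collapsed, i.e.\ $\m=\Hs^N$, then $\dim_\Hs\Sing u\le N-7$.
\end{enumerate}
\end{theorem}

By scaling, (i) shows that harmonic maps from a whole non-compact $\RCD(0,6)$ space to $\Bc_{\pi/2}(o)$ are constant.

\begin{theorem}\label{thm:partial}
Let $(\X,\dd,\m)$ be an $\RCD(K,N)$ space, let $\Y$ be a $\CAT(1)$ space, and let $u:\Omega\to\Y$ be harmonic with $u(\Omega)\subset\Bc_\rho(o)$. Assume that either
\[
{\rm(a)}\ \ \rho<\pi,\qquad\text{or}\qquad{\rm(b)}\ \ \rho<\infty\text{ and $\Y$ is proper and simply connected.}
\]
There are $\varepsilon,C>0$ and $p_0>2$, depending only on $K,N,\rho$ and, in case {\rm(b)}, on $(\Y,o)$, such that the following hold.
\begin{enumerate}
\item[(i)] If $B_r(x)\Subset\Omega$, $r\le r_0$ and
\[
\E(x,r):=r^2\fint_{B_r(x)}|\dd u|^2_{\rm HS}\de\m\le\varepsilon,
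\]
then $u$ is locally Lipschitz in $B_{r/4}(x)$, and $r^2|\dd u|^2\le C\E(x,r)$ a.e.\ there.
\item[(ii)] $\m(\Sing u)=0$ and $\dim_\Hs\Sing u\le N-p_0$.
\item[(iii)] If $\X$ is non-collapsed, then $\dim_\Hs\Sing u\le N-3$.
\end{enumerate}
\end{theorem}

In particular, for compact simply connected targets no assumption on the image is needed. The two examples above, multiplied by Euclidean factors, show that $6$ is the largest integer allowed in Theorem \ref{thm:hemi}(i) and that the bounds $N-7$ and $N-3$ are attained.

To reach dimension $6$ we need the following inequality, with its exact constants.

\begin{theorem}\label{thm:BES}
Let $u$ be a locally Lipschitz harmonic map from an open subset of an $\RCD(K,N)$ space to a $\CAT(1)$ space. Then $w:=|\dd u|$ belongs to $W^{1,2}_{\rm loc}$ and, weakly,
\begin{equation}\label{eq:BES}
\Delta w\ge\frac{|\nabla w|^2}{(N-1)w}+Kw-\big(|\dd u|^2_{\rm HS}-w^2\big)w,
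\end{equation}
where the quotient is set to $0$ on $\{w=0\}$.
\end{theorem}

Compared with \cite[Theorem 1.2]{Gen26}, the Kato term and the term $w^3$ are new. Equality holds for the identity of a spherical cap, and for the function $|x|^{2-N}$ on $\R^N\setminus\{0\}$. The first example also shows that, with our normalization of $|\dd u|_{\rm HS}$, the factor $(n+2)^{-1}$ displayed in \cite[Theorem 1.2]{Gen26} has to be omitted.

We leave three questions open. We do not know whether Theorem \ref{thm:hemi}(i) holds for $6<N<7$, whether the bounds $N-3$ and $N-7$ hold on collapsed spaces, or whether the assumptions on $\Y$ in (b) can be dropped. Simple connectivity is not required in \cite{SU82,Lin97,GJZ19}.

Theorem \ref{thm:BES} starts from the Hopf-Lax regularization of \cite{ZZ18,ZZZ19}. We replace the perturbation arguments of \cite{ZZ18,Gig23,MS22} by a maximization over transport plans with bounded marginals, and we obtain the Kato term from the invariance of the energy under time change. For Theorem \ref{thm:partial} we adapt the projection method of \cite{HL87,HKL88} and compare $u$ with harmonic maps into the cone over $\Y$. The step from continuity to Lipschitz continuity is the theorem of \cite{Gen26}. To run Federer's dimension reduction \cite{Fed70}, we move competitors between different spaces using heat kernel barycenters, as in \cite{Stu05}, for which we prove a sharp energy bound. Theorem \ref{thm:hemi} combines these tools with stability arguments in the style of \cite{SSY75,SU84} and a convexity argument related to \cite{SS94}.

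Section \ref{sec:prel} collects notation and known results. Section \ref{sec:main} contains the proofs of Theorems \ref{thm:BES}, \ref{thm:partial} and \ref{thm:hemi}, in this order.

\section{Preliminaries}\label{sec:prel}
The measure $\m$ has full support, $n\le N$ is the essential dimension of $\X$, and $\CAT$ spaces are complete and geodesic. Laplacian inequalities are tested against nonnegative functions in $\Lip_c$.

We use freely the Bishop-Gromov and Poincar\'e inequalities and their standard consequences \cite{BB11,HKST15}. These include the Sobolev-Poincar\'e inequalities for metric valued maps, Gehring's lemma, Moser's estimate and the weak Harnack inequality. They also include the fact that a continuous $f$ satisfies $\Delta f\ge0$ if, on every relatively compact open set $V$, it lies below each harmonic function in $C(\overline V)$ that dominates it on $\partial V$. We also use Laplacian comparison \cite{Gig15} and the local Lipschitz continuity of functions with bounded Laplacian \cite{Jia14}.

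Let $\h_t$ be the heat flow and $I(t):=\int_0^t\exp(2Ks)\de s$. For bounded $f$ we have \cite{AGS15}
\begin{equation}\label{eq:revP}
2I(t)|\nabla\h_tf|^2\le\h_t(f^2).
\end{equation}
Set $A_\tau G:=\frac1\tau\int_0^\tau\h_sG\de s$. By the Gaussian bounds \cite{JLZ16}, $\int\dd^3(x,\cdot)\de\h_\tau\delta_x=O(\tau^{3/2})$, and $A_\tau G(x)\to G(x)$ at the Lebesgue points of a bounded $G$. Suppose that $f,G$ are bounded, and that near $x$ the function $f$ is Lipschitz with $\Delta f\ge G$. Multiplying by a cut-off with bounded Laplacian gives
\begin{equation}\label{eq:heat}
\h_\tau f(x)-f(x)\ge\tau A_\tau G(x)-o(\tau).
\end{equation}
Let $\mathcal T$ be the rational span of the functions $\h_s\chi$, with $s>0$ rational and $\chi$ in a countable dense subset of $C_c(\X)$. For a.e.\ $x$ the vectors $\nabla\varphi(x)$, $\varphi\in\mathcal T$, are dense in the tangent space. If $\varphi\in\mathcal T$, then $\varphi$ and $\Delta\varphi$ are bounded and Lipschitz. Bochner's inequality gives $\Delta|\nabla\varphi|^2\ge-C$, so $|\nabla\varphi|^2$ has an upper semicontinuous representative.

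\begin{theorem}[{\cite[Theorem 1.1 and Section 1.4]{BHS21}}]\label{thm:BHS}
Suppose that the $\RCD(K,N)$ space $\X$ satisfies the Bakry-\'Emery condition ${\rm BE}(k,\infty)$ for a bounded lower semicontinuous function $k$. Let $p\ge2$. If $k\ge k_0$ near all geodesics from $x$ to $y$, then
\[
\limsup_{\tau\downarrow0}\tau^{-1}\big(W_p^p(\h_\tau\delta_x,\h_\tau\delta_y)-\dd^p(x,y)\big)\le-pk_0\dd^p(x,y).
\]
Moreover $W_p(\h_\tau\delta_x,\h_\tau\delta_y)\le\exp(-K\tau)\dd(x,y)$ for all $x,y,\tau$.
\end{theorem}

\begin{theorem}[\cite{HS22}]\label{thm:HS}
For $\varphi\in\mathcal T$, multiply lengths by $\exp\varphi$ and the measure by $\exp(2\varphi)$. The resulting space is $\RCD(K',N+1)$ for some $K'$, and it satisfies ${\rm BE}(k,\infty)$ with
\[
k=\exp(-2\varphi)\big(K-\Delta\varphi-(N-2)|\nabla\varphi|^2\big).
\]
\end{theorem}

We regard $\Y$ as the unit sphere of its Euclidean cone $\Co$, which is $\CAT(0)$ \cite{BH99}. In $\Co$ we write $|z-z'|$ for the distance, $|z|$ for the distance from the vertex, and $(1-s)z+sz'$ for geodesic interpolation. We set $\Pi z:=z/|z|$ and
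\[
\langle z,z'\rangle:=\tfrac12\big(|z|^2+|z'|^2-|z-z'|^2\big).
\]
Thus $\langle P,Q\rangle=\cos\min\{\dd_\Y(P,Q),\pi\}$ for $P,Q\in\Y$. The convex function $-\langle\cdot,Q\rangle$ is the Busemann function of the ray through $Q$. The asymptotic unit speed ray starting at $z$ is denoted by $s\mapsto z+sQ$. It satisfies
\[
\langle z+sQ,Q\rangle=\langle z,Q\rangle+s,\qquad|z+sQ|^2=|z|^2+2s\langle z,Q\rangle+s^2.
\]
The barycenter $b$ of finitely many points $P_\alpha$, with weights $a_\alpha\ge0$ of sum $1$, satisfies the variance inequality
\begin{equation}\label{eq:var}
\textstyle\sum a_\alpha|z-P_\alpha|^2\ge\sum a_\alpha|b-P_\alpha|^2+|z-b|^2\qquad\text{for all }z\in\Co.
\end{equation}
If $b'$ corresponds to weights $a'_\alpha$, adding two such inequalities gives
\begin{equation}\label{eq:var2}
\textstyle2|b-b'|^2\le\sum(a_\alpha-a'_\alpha)\big(|b'-P_\alpha|^2-|b-P_\alpha|^2\big).
\end{equation}
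In particular $b$ is a Lipschitz function of the weights.

By \cite{GT21}, a Korevaar-Schoen Sobolev map $v$ with values in $\Co$ is approximately metrically differentiable a.e. The square of its metric differential is a quadratic form $g_v$ on the $n$-dimensional tangent space. Its trace is $e_v:=|\dd v|^2_{\rm HS}$, and its largest eigenvalue is $|\dd v|^2$. The Korevaar-Schoen energy is $(n+2)^{-1}\int e_v\de\m$. If the closure of a countable set $\{P_\alpha\}$ contains the image of $v$, then
\begin{equation}\label{eq:gsup}
g_v(V)=\sup_\alpha\big(\nabla|v-P_\alpha|\cdot V\big)^2 .
\end{equation}
Inequalities between distances pass to metric differentials. Hence $e_{\Pi v}\le e_v/|v|^2$, and
\begin{align}
\sqrt{e_{(1-\eta)v+\eta v'}}&\le(1-\eta)\sqrt{e_v}+\eta\sqrt{e_{v'}}+|v-v'||\nabla\eta|,\label{eq:interp}\\
e_{\frac12v+\frac12v'}+\tfrac14\big|\nabla|v-v'|\big|^2&\le\tfrac12(e_v+e_{v'}).\label{eq:mid}
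\end{align}
If $v$ is Lipschitz, then $s^{-1}\sup_{B_s(x)}|v-v(x)|\to|\dd v|(x)$ as $s\to0$, for a.e.\ $x$. If $v$ is bounded on $\X$ and locally Sobolev in $U$, then
\begin{equation}\label{eq:dens}
\tfrac1{2t}\h_t\big(|v-v(x)|^2\big)(x)\to e_v(x)\quad\text{a.e.\ and in }L^1_{\rm loc}(U)\text{ as }t\to0.
\end{equation}
For the a.e.\ convergence see \cite{MS22,Gig23}. Equi-integrability follows from the Gaussian bounds and the local inequality $|v(x)-v(y)|\le\dd(x,y)(G(x)+G(y))$ with $G\in L^2$.

\begin{definition}
A map $u\in W^{1,2}_{\rm loc}(\Omega,\Y)$ is \emph{harmonic} if $\int_Ee_u\le\int_Ee_v$ whenever $E\subset\Omega$ is compact and $v\in W^{1,2}_{\rm loc}(\Omega,\Y)$ equals $u$ outside $E$. Put $\rho_*=\pi$ in case (a) and $\rho_*=\infty$ in case (b). A map is \emph{admissible} if its image lies in $\Bc_{\rho'}(o)$ for some $\rho'<\rho_*$. An admissible $u$ is \emph{minimizing} if the above inequality holds for admissible $v$.
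\end{definition}

Solutions of the Dirichlet problem, as considered in \cite{Gen26}, are harmonic. We prove Theorems \ref{thm:hemi} and \ref{thm:partial} for all minimizing maps, since this class is stable under blow-up. Theorem \ref{thm:hemi} falls under case (a).

\begin{theorem}\label{thm:known}
Let $B=B_r(x)$ with $r\le r_0$.
\begin{enumerate}
\item[(i)] {\rm\cite{GT21,Gig23}} The Dirichlet problem in $B$, with Sobolev datum in a $\CAT(0)$ space, has a solution $h$. It satisfies $\Lip(h|_{B_{r/4}(x)})^2\le C(K,N)\fint_Be_h$.
\item[(ii)] {\rm\cite{Sak23}} The Dirichlet problem in $B$ is solvable among maps into a closed ball of radius less than $\pi/2$ in a $\CAT(1)$ space.
\item[(iii)] {\rm\cite[Theorem 1.1]{Gen26}} The solutions in {\rm(ii)} are locally Lipschitz.
\end{enumerate}
\end{theorem}

Finally, suppose that $\RCD(K,N)$ spaces $\X_j$ converge to $\X$ in the pointed measured Gromov-Hausdorff sense, realized in a common proper space. We use the following facts from \cite{GMS15,AH17}. Sequences bounded in $W^{1,2}_{\rm loc}$ subconverge strongly in $L^2_{\rm loc}$. For bounded continuous $\chi$ the heat flows $\h^j_t\chi$ converge locally uniformly, and also strongly in $W^{1,2}$ if $\chi\in C_c$. If $\varphi_j$ converges strongly in $W^{1,2}$ and is equi-Lipschitz, then $\nabla f_j\cdot\nabla\varphi_j$ converges weakly (strongly) in $L^2$ whenever $f_j$ converges weakly (strongly) in $W^{1,2}$.

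\section{Main results}\label{sec:main}
We begin with two facts about the target.

\begin{lemma}\label{lem:geom}
{\rm(i)} Let $z$ be a Sobolev map into $\Co$, let $s\ge0$ be a Sobolev function, and let $Q\in\Y$ and $a=\langle z,Q\rangle$. Then
\begin{equation}\label{eq:push}
e_{z+sQ}-|\nabla(a+s)|^2\le e_z-|\nabla a|^2 .
\end{equation}
{\rm(ii)} Let $P,Q\in\Y$ and $\theta=\dd_\Y(P,Q)\in(0,\pi/2)$. Then
\[
\ell:=\arcsin\frac{\langle\cdot,P\rangle-\cos\theta\,\langle\cdot,Q\rangle}{\sin\theta}
\]
is $1$-Lipschitz on $\Y$, with $\ell(P)=\theta$ and $\ell(Q)=0$.
\end{lemma}

\begin{proof}
(i) Take points $z,z'$, with corresponding values $a,a'$, and numbers $s'=s+\lambda\ge s\ge0$. The function $\lambda\mapsto|(z+sQ)-(z'+s'Q)|^2-\lambda^2$ is convex, has asymptotic slope $-2(a-a')$, and is at most $|z-z'|^2$ at $\lambda=0$. Therefore
\[
|(z+sQ)-(z'+s'Q)|^2-(a+s-a'-s')^2\le|z-z'|^2-(a-a')^2,
\]
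and \eqref{eq:push} follows by differentiation.

(ii) Let $L$ be the argument of $\arcsin$, viewed as a $1$-homogeneous function on $\Co$. Up to a constant, $2\sin\theta\,L=|\cdot-\cos\theta\,Q|^2-|\cdot-P|^2$. Since $|P-\cos\theta\,Q|=\sin\theta$, Reshetnyak's quadrilateral inequality shows that $L$ is $1$-Lipschitz. Fix $\lambda\in(0,1)$ and $y,y'\in\Y$, and write $\lambda L(y)=\sin\beta$, $\lambda L(y')=\sin\beta'$ with $|\beta|,|\beta'|<\pi/2$. Comparing the values of $\lambda L$ at $\cos\beta'\,y$ and $\cos\beta\,y'$ gives
\[
\sin^2(\beta-\beta')\le\cos^2\beta+\cos^2\beta'-2\cos\beta\cos\beta'\langle y,y'\rangle .
\]
This becomes an identity when $\langle y,y'\rangle$ is replaced by $\cos(\beta-\beta')$. Hence $|\beta-\beta'|\le\dd_\Y(y,y')$, and we let $\lambda\to1$.
\end{proof}

\begin{lemma}\label{lem:EL}
If $u$ is minimizing, then
\begin{equation}\label{eq:EL}
\Delta\langle u,Q\rangle\le-e_u\langle u,Q\rangle\qquad\text{for every }Q\in\Y .
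\end{equation}
Suppose also that $\Omega$ is connected and $u(\Omega)\subset\Bc_{\pi/2}(o)$. Then either $u$ is locally Lipschitz or $\langle u,o\rangle=0$ a.e. In both cases
\begin{equation}\label{eq:stab}
\int e_u\varphi^2\de\m\le\int|\nabla\varphi|^2\de\m\qquad\text{for all compactly supported }\varphi\in W^{1,2}(\Omega).
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\varphi\in\Lip_c(\Omega)$. For any Sobolev map $v$ into $\Y$, with $a=\langle v,Q\rangle$, and for small $t>0$, \eqref{eq:push} gives
\begin{equation}\label{eq:varia}
e_{\Pi(v+t\varphi Q)}\le\frac{e_v+2t\nabla a\cdot\nabla\varphi+t^2|\nabla\varphi|^2}{1+2ta\varphi+t^2\varphi^2}.
\end{equation}
Take $v=u$. Minimality at first order in $t$ is \eqref{eq:EL}.

Now let $Q=o$ and suppose $a\ge0$, so that $a$ is superharmonic. By the weak Harnack inequality, either $a=0$ a.e.\ or $a$ is locally bounded away from zero. In the first case \eqref{eq:stab} is minimality at second order in \eqref{eq:varia}. In the second case Theorem \ref{thm:known}(iii) applies locally, and \eqref{eq:stab} follows by testing \eqref{eq:EL} with $\varphi^2/a$. General $\varphi$ are reached by taking absolute values and by density.
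\end{proof}

The next lemma is the core of Theorem \ref{thm:BES}.

\begin{lemma}\label{lem:boch}
Let $\X$ and $k$ be as in Theorem \ref{thm:BHS}. Let $u:U\to\Y$ be locally Lipschitz on an open set and satisfy \eqref{eq:EL}. Then $w=|\dd u|\in W^{1,2}_{\rm loc}(U)$ and $\Delta w\ge(k-e_u+w^2)w$.
\end{lemma}

\begin{proof}
Fix a small ball $B$ with $2B\Subset U$. By lower semicontinuity it suffices to prove the inequality in $B$ with $k$ replaced by $k_0=\inf_{2B}k$. Functions defined locally are extended to bounded Borel functions on $\X$. Fix $p\ge2$, with conjugate exponent $q$. For small $t>0$, $x\in B$ and $y\in\overline{2B}$, put
\begin{gather*}
\theta=\dd_\Y(u(x),u(y)),\qquad d=\dd(x,y),\qquad c(d)=\frac{d^p}{pt^{p-1}},\\
f(x)=\max_y\,[\theta-c(d)],\qquad S(x)=\{y:\theta-c(d)\ge f(x)-t^2\},\\
G(x,y)=pk_0c(d)-\tan\theta\,\big[e_u(x)-(1-\sqrt t)\,c'(d)^2\big],\qquad g(x)=\min_{y\in S(x)}G(x,y).
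\end{gather*}
Since $u$ is Lipschitz, $d,\theta\le Ct$ for $y\in S(x)$. Hence $0\le f\le Ct$ and $|g|\le Ct$. We claim that, for small $t$,
\begin{equation}\label{eq:claim}
\Delta\exp f\ge g\exp f\qquad\text{in }B.
\end{equation}

\emph{Step 1: the claim implies the lemma.} For a.e.\ $x$, as $t\to0$,
\[
f(x)/t\to\max_{\sigma\ge0}\big(w(x)\sigma-\sigma^p/p\big)=w^q(x)/q .
\]
The maximizer $\sigma=w^{q-1}(x)$ is unique. So, uniformly in $y\in S(x)$, we have $d/t\to w^{q-1}$, $\theta/t\to w^q$ and $c'(d)\to w$. Thus $g/t\to(k_0-e_u+w^2)w^q$. By \eqref{eq:claim} and Caccioppoli's inequality, the functions $(\exp f-1)/t$ are bounded in $W^{1,2}_{\rm loc}(B)$. In the limit $\Delta(w^q/q)\ge(k_0-e_u+w^2)w^q$. We then let $q\to1$ in the same way.

\emph{Step 2: a touching function.} Suppose \eqref{eq:claim} fails. Then for some $\eta>0$ the difference between $\exp f$ and a solution of
\begin{equation}\label{eq:psi}
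\Delta\psi=g\exp f-\eta
\end{equation}
is not subharmonic. By the comparison characterization, there are an open set $V\Subset B$ and a solution $\psi\in C(\overline V)$ of \eqref{eq:psi} in $V$ such that $\psi\ge\exp f$, with equality exactly on a nonempty compact set $T\subset V$. The function $\psi$ is locally Lipschitz in $V$.

We have $f>0$ on $T$. Indeed, near a zero of $f$ we have $x\in S(x)$, so $g\le0$ and $\Delta\psi\le-\eta$. If this zero belonged to $T$, then $\psi$ would attain its minimum $1$ there, against the strong minimum principle.

Set $\varphi=\log\psi$ and $\Phi(x,y)=\theta-c(d)-\varphi(x)$ on $\overline V\times\overline{2B}$, so that $\max\Phi=0$. For small $\delta\in(0,t^2/2)$, the set $\mathcal K=\{\Phi\ge-2\delta\}$ is a compact subset of $V\times2B$. On $\mathcal K$ we have $y\in S(x)$ and $0\le\varphi-f\le2\delta$, and $\theta$ is bounded away from $0$. Let $\xi=(\Phi+\delta)_+$, extended by zero.

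A subscript $y$ will mean that $y$ is frozen. By \eqref{eq:EL}, $\Delta\theta_y\ge\cot\theta_y\,(e_u-|\nabla\theta_y|^2)\ge0$ where $0<\theta_y<\pi/2$. With Laplacian comparison this gives $\Delta\Phi_y\ge-C_1$ on $\{\Phi_y>-2\delta\}$, where $C_1$ is independent of $y$ and $\delta$. Hence
\begin{equation}\label{eq:xi}
\Delta\xi_y^2\ge2|\nabla\xi_y|^2-2C_1\xi_y\qquad\text{on }\X .
\end{equation}

\emph{Step 3: an extremal plan.} Let $\mu$ maximize $\int\xi^2\de\mu$ among the nonnegative measures on $\X\times\X$ whose two marginals are at most $\m$. It exists by weak compactness and is nonzero. We may take it concentrated on $\{\xi>0\}$.

The constraint is preserved by the heat flow. Letting the flow act on the first variable gives $\int(\h_\tau\xi_y^2(x)-\xi^2)\de\mu\le0$. By \eqref{eq:xi},
\begin{equation}\label{eq:small}
\limsup_{\tau\to0}\int A_\tau|\nabla\xi_y|^2(x)\de\mu\le C_1\int\xi\de\mu .
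\end{equation}
Next choose, measurably in $(x,y)$, a $W_p$-optimal coupling $\gamma_\tau^{x,y}$ of $\h_\tau\delta_x$ and $\h_\tau\delta_y$. Put
\[
D_\tau(x,y)=\frac1\tau\Big(\int\Phi\de\gamma^{x,y}_\tau-\Phi(x,y)\Big).
\]
The measure $\int\gamma_\tau^{x,y}\de\mu$ also satisfies the constraint. If $\xi(x,y)>0$, convexity gives
\[
\xi^2(x',y')-\xi^2(x,y)\ge2\xi(x,y)\big(\Phi(x',y')-\Phi(x,y)\big)\qquad\text{on }V\times2B.
\]
The complement of $V\times2B$ has $\gamma^{x,y}_\tau$-measure $o(\tau)$, uniformly on $\mathcal K$. Therefore
\begin{equation}\label{eq:maxp}
\limsup_{\tau\to0}\int\xi D_\tau\de\mu\le0 .
\end{equation}

\emph{Step 4: a lower bound for $D_\tau$.} The marginals of $\mu$ are absolutely continuous. So for $\mu$-a.e.\ $(x,y)$ both points satisfy \eqref{eq:dens} and are Lebesgue points of $e_u$, and $x$ is a Lebesgue point of $\Delta\varphi$ and $|\nabla\varphi|^2$. Fix such a pair. Let $P=u(x)$, $Q=u(y)$, and take $\ell$ from Lemma \ref{lem:geom}. Then
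\[
\int\theta\de\gamma_\tau^{x,y}\ge\h_\tau(\ell\circ u)(x)-\h_\tau(\ell\circ u)(y).
\]
Near $y$ we have $\sin\theta\;\ell\circ u=\langle u,P\rangle-\cos\theta+\frac12\cos\theta\,|u-Q|^2+O(\dd^3(\cdot,y))$. By \eqref{eq:EL}, \eqref{eq:heat} and \eqref{eq:dens} the two contributions of $e_u(y)$ cancel, so
\[
\h_\tau(\ell\circ u)(y)\le o(\tau).
\]
Near $x$, with $a=\langle u,Q\rangle-\cos\theta$, Taylor's formula gives
\[
\ell\circ u=\theta+\frac{\frac12a^2-a\cos\theta-\frac12|u-P|^2}{\sin\theta\cos\theta}+O(\dd^3(\cdot,x)).
\]
By \eqref{eq:EL}, $\Delta(\frac12a^2-a\cos\theta)\ge\sin^2\theta_y|\nabla\theta_y|^2+(\cos^2\theta-a^2)e_u$ near $x$. Hence
\[
\tau^{-1}\big(\h_\tau(\ell\circ u)(x)-\theta\big)\ge-\tan\theta\,\big[e_u(x)-A_\tau|\nabla\theta_y|^2(x)\big]-o(1).
\]
Since $\xi(x,y)>0$, near $x$ we have $\nabla\theta_y=c'(d_y)\nabla d_y+\nabla\varphi+\nabla\xi_y$, with $|\nabla d_y|=1$ a.e. Thus
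\[
|\nabla\theta_y|^2\ge(1-\sqrt t)\,c'(d_y)^2-2t^{-1/2}\big(|\nabla\varphi|^2+|\nabla\xi_y|^2\big).
\]
For small $t$ we have $2t^{-1/2}\tan\theta\le1$. We treat the term $c(d)$ of $\Phi$ by Theorem \ref{thm:BHS} and the term $\varphi$ by \eqref{eq:heat}. Since $\Delta\varphi+|\nabla\varphi|^2=\Delta\psi/\psi$ and $G(x,y)\ge g(x)$, we obtain
\[
\liminf_{\tau\to0}\big[D_\tau(x,y)+A_\tau|\nabla\xi_y|^2(x)\big]\ge G(x,y)-\frac{\Delta\psi}{\psi}(x)\ge\frac{\eta}{\max\psi}-2\delta\sup|g| .
\]
The same estimates bound the bracket from below uniformly in $(x,y)$ and $\tau\le1$, because $u$ is Lipschitz and $\theta$ is bounded away from $0$ on $\mathcal K$. Integrate against $\xi\mu$ and use Fatou's lemma, \eqref{eq:small}, \eqref{eq:maxp} and $\xi\le\delta$. This gives $\eta/\max\psi\le\delta(C_1+2\sup|g|)$, which is false for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BES}]
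We prove \eqref{eq:BES} for every locally Lipschitz solution of \eqref{eq:EL}. By Lemma \ref{lem:EL}, applied on small balls, this covers the theorem.

Let $\varphi\in\mathcal T$. The time change of Theorem \ref{thm:HS} multiplies $\Delta$ and $e_u$ by $\exp(-2\varphi)$, and $w$ by $\exp(-\varphi)$. It therefore preserves \eqref{eq:EL}. Since $N\ge2$, the function $k$ of Theorem \ref{thm:HS} is lower semicontinuous. Lemma \ref{lem:boch} in the new space gives, for $\tilde w=w\exp(-\varphi)$,
\[
\Delta\tilde w\ge\big(K-\Delta\varphi-(N-2)|\nabla\varphi|^2-e_u+w^2\big)\tilde w .
\]
By the Leibniz rule,
\[
\Delta w\ge2\nabla\varphi\cdot\nabla w-(N-1)w|\nabla\varphi|^2+(K-e_u+w^2)w .
\]
Thus $\Delta w$ is a measure with nonnegative singular part, and its density dominates the supremum of the right-hand side over the countable set $\mathcal T$. This supremum is the right-hand side of \eqref{eq:BES}.
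\end{proof}

We turn to Theorem \ref{thm:partial}. Competitors will be built in $\Co$ and brought back to $\Y$ by the next lemma.

\begin{lemma}\label{lem:proj}
Let $\rho<\rho_*$ and $A=\Bc_\rho(o)$. There are $\delta_0\in(0,1/20]$ and $\Lambda$, depending only on $\rho$ and, in case {\rm(b)}, on $(\Y,o)$, with the following property. Let $U$ be a bounded open subset of an $\RCD$ space, $z\in W^{1,2}(U,\Co)$, and $E\subset U$ Borel. Then there is an admissible $\hat z\in W^{1,2}(U,\Y)$ such that
\[
\hat z=\Pi z\quad\text{where }\dist(z,A)\le\delta_0,\qquad\int_Ee_{\hat z}\le\Lambda\int_Ee_z .
\]
\end{lemma}

\begin{proof}
Let $\zeta:\Co\to[0,1]$ be Lipschitz, equal to $1$ within distance $\delta_0$ of $A$ and to $0$ beyond distance $2\delta_0$.

In case (a), choose $\delta_0$ with $\rho'=\rho+4\delta_0<\pi$. Let $\hat z$ be the point at fraction $\zeta(z)$ of the geodesic from $o$ to $\Pi z$, and let $\hat z=o$ if $\zeta(z)=0$. By comparison with $\mathbb S^2$, the geodesic contraction of $\Bc_{\rho'}(o)$ is Lipschitz with a constant depending only on $\rho'$. So $z\mapsto\hat z$ is Lipschitz, as required.

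In case (b), let $\delta_0=1/20$. Cover the compact set $\Bc_{\rho+1}(o)$ by finitely many balls $B_{1/10}(y_\alpha)$. Let $\Sigma$ be the nerve of this cover, a subcomplex of a Euclidean simplex $D$. A Lipschitz partition of unity defines $F_0:\Bc_{\rho+1}(o)\to\Sigma$. Let $F:\Co\to D$ be a Lipschitz extension of $F_0\circ\Pi$ from the support of $\zeta$. Define a Lipschitz map $H:\Sigma\to\Y$ by applying $\Pi$ to the barycenter of the $y_\alpha$. Then $|H(F_0(y))-y|\le1/5$.

Since $\Y$ is simply connected, $H$ extends continuously to the union $\Sigma'$ of $\Sigma$ and the $2$-skeleton of $D$. Subdividing finely and filling by geodesics, we make the extension Lipschitz.

We now push $v=F\circ z$ into $\Sigma'$. Suppose that $v$ takes values in a subcomplex strictly containing $\Sigma'$, and let $\sigma$ be a maximal face of it that is not in $\Sigma'$. Then $\dim\sigma\ge3$. For $a$ in a fixed small ball in the interior of $\sigma$, let $R_a$ be the radial projection from $a$ to $\partial\sigma$ on $\sigma$, and the identity on the other faces. Its local Lipschitz constant at $y$ is at most $C/|y-a|$. Since $\dim\sigma\ge3$, the average of $|y-a|^{-2}$ over $a$ is bounded uniformly in $y$. By Fubini there is $a$ with
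\[
\m(\{v=a\})=0,\qquad\int_U\frac{e_v}{|v-a|^2}<\infty,\qquad\int_E\frac{e_v}{|v-a|^2}\le C\int_Ee_v .
\]
Approximating $R_a$ by $y\mapsto a+\min\{1,j|y-a|\}(R_a(y)-a)$, we see that $R_a\circ v$ is Sobolev, with energy in $E$ at most $C\int_Ee_v$.

After finitely many such steps we get a Sobolev map $v'$ into $\Sigma'$. It equals $F\circ z$ where $\zeta(z)>0$, and $\int_Ee_{v'}\le C\int_Ee_z$. Set
\[
\hat z=\Pi\big((1-\zeta(z))H(v')+\zeta(z)z\big).
\]
The argument of $\Pi$ has norm at least $4/5$, and $\hat z$ is bounded. The estimate follows from \eqref{eq:interp}.
\end{proof}

\begin{lemma}\label{lem:cacc}
Let $u:\Omega\to\Bc_\rho(o)$ be minimizing. There are $C$ and $p_0>2$ such that, if $B_{2r}(x)\Subset\Omega$, $2r\le r_0$ and $P\in\Co$, then
\begin{equation}\label{eq:cacc}
\E(x,r)\le C\fint_{B_{2r}(x)}|u-P|^2,\qquad\Big(\fint_{B_r(x)}e_u^{p_0/2}\Big)^{2/p_0}\le C\fint_{B_{2r}(x)}e_u .
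\end{equation}
In particular $\E(x,r)\le C$.
\end{lemma}

\begin{proof}
For $r\le s<s'\le2r$, let $\eta$ be the linear cut-off between $B_s$ and $B_{s'}$. Apply Lemma \ref{lem:proj} to $z=(1-\eta)u+\eta P$ and $E=B_{s'}$. Minimality and \eqref{eq:interp} give
\[
\int_{B_s}e_u\le2\Lambda\int_{B_{s'}\setminus B_s}e_u+\frac{2\Lambda}{(s'-s)^2}\int_{B_{2r}}|u-P|^2 .
\]
Hole filling and the usual iteration yield the first inequality. With the Sobolev-Poincar\'e inequality it becomes a reverse H\"older inequality, and Gehring's lemma yields the second. For the last assertion take $P$ to be the vertex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}(i) and (ii)]
We first find $\sigma,\varepsilon_1>0$ such that
\begin{equation}\label{eq:decay}
\E(x,2r)\le\varepsilon_1\quad\Longrightarrow\quad\E(x,\sigma r)\le\tfrac12\E(x,2r).
\end{equation}
Rescale so that $r=1$ and $B=B_1(x)$ has measure $1$. Write $\E=\E(x,2)\le1$ and fix $\delta\le\delta_0$. By \eqref{eq:cacc} and the Poincar\'e inequality, there is $Q\in\Bc_\rho(o)$ with $\int_B(e_u+|u-Q|^2)^{p_0/2}\le C\E^{p_0/2}$. The set $D=B\cap\{|u-Q|>\delta/2\}$ has measure at most $C_\delta\E$. By H\"older's inequality, with $2\gamma=1-2/p_0$,
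\begin{equation}\label{eq:bad}
\int_D\big(e_u+|u-Q|^2\big)\le C_\delta\E^{1+2\gamma}.
\end{equation}
Let $\bar u$ be the nearest point projection of $u$ to the convex set $\{|\cdot-Q|\le\delta\}\subset\Co$. Let $h$ solve the Dirichlet problem in $B$ with values in this set and datum $\bar u$. Let $\chi$ be the piecewise linear function of $|u-Q|$ that equals $0$ up to $\delta/2$ and $1$ from $\delta$ on. Set $z=(1-\chi)h+\chi u$.

Then $|z-u|=(1-\chi)|h-\bar u|\in W^{1,2}_0(B)$, and at each point either $z=u$ or $|z-Q|\le\delta$. So $\Pi z$, extended by $u$, is an admissible competitor. By \eqref{eq:interp} and \eqref{eq:bad},
\[
\int_Be_{\bar u}\le\int_Be_u\le\frac1{(1-\delta)^2}\int_B\big(\sqrt{e_h}+5\sqrt{e_u}\,1_D\big)^2\le\int_Be_h+(C\delta+C_\delta\E^\gamma)\E .
\]
On the other hand, \eqref{eq:mid} and the minimality of $h$ give $\frac12\int_B|\nabla|h-\bar u||^2\le\int_B(e_{\bar u}-e_h)$. The Poincar\'e inequality in $W^{1,2}_0(B)$ and \eqref{eq:bad} then give $\int_B|u-h|^2\le(C\delta+C_\delta\E^\gamma)\E$. For $\sigma\le1/8$, we use \eqref{eq:cacc} with $P=h(x)$ and Theorem \ref{thm:known}(i) to get
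\[
\E(x,\sigma)\le C\big(\sigma^2+\sigma^{-N}(\delta+C_\delta\E^\gamma)\big)\E .
\]
Choosing $\sigma$, then $\delta$, then $\varepsilon_1$ proves \eqref{eq:decay}.

Now let $\E(x,r)\le\varepsilon$ with $\varepsilon$ small. Iterating \eqref{eq:decay} gives $\alpha>0$ such that $\E(y,s)\le C(s/r)^{2\alpha}\varepsilon$ for $y\in B_{r/2}(x)$ and $s\le r/2$. By the Poincar\'e inequality, $u$ is H\"older continuous in $B_{r/2}(x)$, with oscillation at most $C\sqrt\varepsilon<\delta_0$. By Theorem \ref{thm:known}(iii) it is locally Lipschitz there.

The estimate follows as in \cite{Ser95,Gen26}. Let $a=\langle u,u(x)\rangle\in[1/2,1]$ and $w=|\dd u|$. From $\Delta a\le-e_ua$ and $\Delta w\ge(K-e_u)w$ we get $\operatorname{div}(a^2\nabla(w/a))\ge Kaw$. Moser's estimate proves (i).

By (i), if $x\in\Sing u$ then $\E(x,r)>\varepsilon$ for all small $r$. This excludes Lebesgue points of $e_u$, so $\m(\Sing u)=0$. If $|\dd u|\in L^p_{\rm loc}$ with $p\ge2$, H\"older's inequality also gives
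\begin{equation}\label{eq:singvol}
\m(B_r(x))\le Cr^p\int_{B_r(x)}|\dd u|^p\qquad\text{for $x\in\Sing u$ and small $r$.}
\end{equation}
Locally $\m(B_r(x))\ge cr^N$. So a disjoint family of $r$-balls centered in a compact subset of $\Sing u$ has $O(r^{p-N})$ members. Hence $\dim_\Hs\Sing u\le N-p$, and we take $p=p_0$.
\end{proof}

The sharp dimension bounds require a compactness theorem on varying spaces. It rests on a nonlinear version of \eqref{eq:revP}.

\begin{lemma}\label{lem:bar}
Let $(\chi_\alpha)$ be a finite continuous partition of unity on $\X$, let $P_\alpha\in\Co$, and set $a_\alpha=\h_t\chi_\alpha$. Let $b(x)$ be the barycenter of the $P_\alpha$ with weights $a_\alpha(x)$, and put $V=\sum a_\alpha|b-P_\alpha|^2$. Then $b$ is Lipschitz and $e_b\le V/(2I(t))$ a.e.
\end{lemma}

\begin{proof}
The weights are Lipschitz, and hence so is $b$. By \eqref{eq:revP} and Jensen's inequality, at a.e.\ point
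\begin{equation}\label{eq:fisher}
\textstyle2I(t)\big|\sum c_\alpha\nabla a_\alpha\big|^2\le\sum a_\alpha c_\alpha^2\qquad\text{for all real }c_\alpha .
\end{equation}
Let $f_\alpha=|b-P_\alpha|$. At a.e.\ point choose an orthonormal basis $(E_i)$ diagonalizing $g_b$, with eigenvalues $\lambda_i^2$. Since $(\dd f_\alpha)^2\le g_b$, we can write $\dd f_\alpha(E_i)=\lambda_ic_{\alpha i}$ with $\sum_ic_{\alpha i}^2\le1$. Differentiating \eqref{eq:var2} in the direction $E_i$ gives
\[
\textstyle\lambda_i^2\le-\lambda_i\sum_\alpha f_\alpha c_{\alpha i}\,\dd a_\alpha(E_i).
\]
By \eqref{eq:fisher}, $2I(t)\lambda_i^2\le\sum_\alpha a_\alpha f_\alpha^2c_{\alpha i}^2$. Now sum over $i$.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $(\X_j,x_j)\to(\X,\bar x)$ be a converging sequence of $\RCD(K,N)$ spaces with diverging diameters. Let $u_j:B_{R_j}(x_j)\to\Bc_\rho(o_j)\subset\Y_j$ be minimizing, with $R_j\to\infty$. In case {\rm(b)} assume that $(\Y_j,o_j)$ is independent of $j$.

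After passing to a subsequence, there is a minimizing map $u:\X\to\Bc_\rho(o)$ into an ultralimit $(\Y,o)=\lim_\omega(\Y_j,o_j)$ such that $e_{u_j}\m_j\rightharpoonup e_u\m$. For every $P=[P_j]\in\Y$ we have $|u_j-P_j|\to|u-P|$ in $L^2_{\rm loc}$ along $\omega$. Limits of singular points of $u_j$ are singular points of $u$.
\end{proposition}

In case (b) the ultralimit is the original target, since that space is proper.

\begin{proof}
Balls without a specified center are centered at the base points. By Lemma \ref{lem:cacc}, $e_{u_j}$ is bounded in $L^{p_0/2}_{\rm loc}$. We may assume that $e_{u_j}\m_j\rightharpoonup\bar e\,\m$.

\emph{Step 1: the limit map.} For each $l$, cover $B_l$ with bounded overlap by balls of radius $1/l$, in number independent of $j$, and apply the Poincar\'e inequality on each. This produces countably many sequences $Q_{\alpha,j}\in\Bc_\rho(o_j)$ such that the functions $f_{\alpha,j}=|u_j-Q_{\alpha,j}|$ satisfy
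\[
\lim_{l\to\infty}\limsup_j\int_{B_R}\min_{\alpha\le l}f_{\alpha,j}^2\de\m_j=0\qquad\text{for every }R.
\]
Pass to a subsequence with $f_{\alpha,j}\to f_\alpha$ in $L^2_{\rm loc}$ for every $\alpha$. Fix a non-principal ultrafilter $\omega$ and let $Q_\alpha=[Q_{\alpha,j}]$. Almost everywhere,
\[
\inf_\alpha f_\alpha=0,\qquad|f_\alpha-f_\beta|\le|Q_\alpha-Q_\beta|\le f_\alpha+f_\beta .
\]
By completeness there is a unique $u(x)\in\overline{\{Q_\alpha\}}$ with $f_\alpha(x)=|u(x)-Q_\alpha|$ for all $\alpha$. Since $|\nabla f_\alpha|^2\le\bar e$, the map $u$ is locally Sobolev. The convergence of $|u_j-P_j|$ follows because this function differs from $\min_{\alpha\le l}(f_{\alpha,j}+|Q_{\alpha,j}-P_j|)$ by at most $2\min_{\alpha\le l}f_{\alpha,j}$.

\emph{Step 2: $e_u\le\bar e$.} Take $\varphi_1,\dots,\varphi_n\in\mathcal T$ and their equi-Lipschitz, strongly convergent approximations $\varphi_{i,j}$ on $\X_j$. Let $\Gamma$ and $\Gamma_j$ be the largest eigenvalues of the Gram matrices of their gradients. For any indices $\alpha_i$,
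\[
\textstyle\sum_i(\nabla f_{\alpha_i,j}\cdot\nabla\varphi_{i,j})^2\le\sum_ig_{u_j}(\nabla\varphi_{i,j})\le\Gamma_je_{u_j}.
\]
The scalar products on the left converge weakly, while $\Gamma_j$ is bounded and converges strongly. Hence $\sum_i(\nabla f_{\alpha_i}\cdot\nabla\varphi_i)^2\le\Gamma\bar e$ a.e. By \eqref{eq:gsup}, $\sum_ig_u(\nabla\varphi_i)\le\Gamma\bar e$. At a.e.\ point we can let $(\nabla\varphi_i)$ approach an orthonormal basis, which gives $e_u\le\bar e$.

\emph{Step 3: transfer of competitors.} Let $v$ be admissible, locally Sobolev, and equal to $u$ outside $B_R$. We show that
\begin{equation}\label{eq:limsup}
\int_{B_R}\bar e\le\int_{B_R}e_v .
\end{equation}
Enlarge $\rho$ so that $v$ takes values in $\Bc_\rho(o)$. Fix $\delta\le\delta_0$ and $s\in(0,1)$, and let $S=B_{R+s}\setminus B_R$. For $t>0$, approximate $v$ by simple maps. This gives finitely many points $P_\alpha=[P_{\alpha,j}]$, with $P_{\alpha,j}\in\Bc_\rho(o_j)$, and a continuous partition of unity $(\chi_\alpha)$ on the ambient space such that $\int_{B_{R+2}}\sum\chi_\alpha|v-P_\alpha|^2\le t^2$. By \eqref{eq:dens}, Minkowski's inequality and the Gaussian bounds,
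\begin{equation}\label{eq:W}
F_t:=\textstyle\sum(\h_t\chi_\alpha)|v-P_\alpha|^2\quad\text{satisfies}\quad\dfrac{F_t}{2I(t)}\to e_v\ \text{ in }L^1(B_{R+1})\text{ as }t\to0 .
\end{equation}
Let $b_j,V_j$ be given by Lemma \ref{lem:bar} on $\X_j$, for $\chi_\alpha$ and $P_{\alpha,j}$. The $V_j$ are equi-Lipschitz, and by \eqref{eq:var} their $\omega$-limit is at most $F_t$. We also have
\[
\dist(b_j,\Bc_\rho(o_j))^2\le V_j,\qquad|b_j-u_j|^2\le\textstyle\sum(\h^j_t\chi_\alpha)|u_j-P_{\alpha,j}|^2,
\]
and on $S$ the last sum converges to $F_t$ along $\omega$.

Let $z_j$ interpolate linearly, across $S$, between $b_j$ on $B_R$ and $u_j$ outside $B_{R+s}$. Apply Lemma \ref{lem:proj} with $E=S\cup(B_R\cap\{V_j>\delta^2\})$. On $B_R\setminus E$ we have $\hat z_j=\Pi b_j$ and $|b_j|\ge1-\delta$. Comparing $u_j$ with $\hat z_j$ and taking the $\omega$-limit gives
\[
\int_{B_R}\bar e\le\frac1{(1-\delta)^2}\int_{B_R}\frac{F_t}{2I(t)}+\Lambda\int_{B_R\cap\{F_t\ge\delta^2\}}\frac{F_t}{2I(t)}+3\Lambda\int_S\Big(\frac{F_t}{2I(t)}+\bar e+\frac{F_t}{s^2}\Big).
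\]
Let $t\to0$. By \eqref{eq:W}, the middle term and $\int_SF_t$ tend to zero. Letting $\delta,s\to0$ proves \eqref{eq:limsup}.

With $v=u$, \eqref{eq:limsup} and Step 2 give $\bar e=e_u$. For general $v$, \eqref{eq:limsup} then says that $u$ is minimizing. Finally, at a limit $y$ of singular points, Theorem \ref{thm:partial}(i) and the convergence of energies give $\E(y,r)\ge\varepsilon$ for all $r\le1$. So $u$ is not Lipschitz near $y$.
\end{proof}

A \emph{blow-up} of $u$ at $x$ is a limit of rescalings at $x$, with normalized measures, given by Proposition \ref{prop:comp}. An \emph{$N$-cone} is a metric cone $C(\Z)$ with measure $r^{N-1}\dd r\otimes\m_\Z$, where $\Z$ is an $\RCD(N-2,N-1)$ space or a point.

\begin{lemma}\label{lem:homog}
Let $u$ be minimizing on an $N$-cone, with $N>2$. Then its blow-ups at the vertex are invariant under dilations.
\end{lemma}

\begin{proof}
By the description of Sobolev functions on warped products \cite{GH18} and \eqref{eq:gsup}, we have $e_u=|\partial_ru|^2+r^{-2}e_{u(r,\cdot)}$, where $|\partial_ru|^2=g_u(\nabla r)$. Let $J(R)=\int_{B_R}e_u$. The vertex has zero capacity, so for a.e.\ $R$ the map $(r,z)\mapsto u(R,z)$ is a competitor in $B_R$. This gives
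\[
J(R)\le\frac R{N-2}\Big(J'(R)-R^{N-1}\int_\Z|\partial_ru|^2(R,\cdot)\de\m_\Z\Big).
\]
Equivalently, $(R^{2-N}J)'\ge R\int_\Z|\partial_ru|^2(R,\cdot)\de\m_\Z$. So $R^{2-N}J(R)$ has a limit as $R\to0$. By convergence of energies, the corresponding ratio for a blow-up is constant. The same inequality, applied to the blow-up, shows that its radial derivative vanishes.
\end{proof}

\begin{proposition}\label{prop:fed}
Fix $\rho$ and, in case {\rm(b)}, the target. Let $N_0\ge2$ be an integer. Suppose that minimizing maps into $\Bc_\rho(o)$ from non-collapsed spaces of dimension $N_0$ have no singular points. Then on non-collapsed spaces of dimension $N>N_0$ they satisfy $\dim_\Hs\Sing u\le N-N_0-1$.
\end{proposition}

\begin{proof}
By \cite{DG18}, $N$ is an integer and all tangent spaces are non-collapsed $N$-cones. The tangents of $\R^k\times C(\Z)$ at points off the axis $\R^k\times\{0\}$ split off $\R^{k+1}$. If $\R\times\X'$ is a non-collapsed $\RCD(0,N)$ space, then $\X'$ is a non-collapsed $\RCD(0,N-1)$ space.

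Suppose $\Hs^s(\Sing u)>0$ for some $s>N-N_0-1\ge0$. If $S\subset\Sing u$ is a Borel set with $\Hs^s(S)>0$, then $\Hs^s$-almost every point of $S$ has positive upper density for the content $\Hs^s_\infty$. This content is upper semicontinuous under Hausdorff convergence of compact sets. So at such a point there is a blow-up along which the rescalings of $S$ converge to a set of positive $\Hs^s$-measure. By Proposition \ref{prop:comp} that set consists of singular points.

One blow-up brings us to a cone $\R^k\times C(\Z)$. If the singular points off the axis have positive $\Hs^s$-measure, a further blow-up increases $k$. After finitely many steps, the singular points on the axis have positive $\Hs^s$-measure. Every point of the axis is a vertex. By Lemma \ref{lem:homog}, one more blow-up makes $u$ dilation invariant and keeps this property.

Now blow up at a density point $x_0\ne0$ of the singular points on the axis, at scales $r_j$. For each $\lambda\in\R$ and large $j$, the rescaled maps are invariant under $x\mapsto(1+\lambda r_j)x+\lambda x_0$. Hence the limit has the form $u(\lambda,x')=u'(x')$ on $\R\times\X'$, and $\Hs^s(\R\times\Sing u')>0$.

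The map $u'$ is minimizing. Indeed, let $v'$ be an admissible competitor in a ball $B'$. Use $v'$ for $|\lambda|\le L$, interpolate in $\Co$ to $u'$ on $E=\{L<|\lambda|<L+1\}\times B'$, and apply Lemma \ref{lem:proj} with a ball containing both images. This gives $2L\int_{B'}e_{u'}\le2L\int_{B'}e_{v'}+C$ with $C$ independent of $L$, and we let $L\to\infty$.

Since $\Sing u'\ne\emptyset$, we must have $N-1>N_0$. By induction on $N$, the set $\R\times\Sing u'$ has dimension at most $N-N_0-1<s$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}(iii)]
By (ii) there are no singular points when $N=2$. Apply Proposition \ref{prop:fed} with $N_0=2$.
\end{proof}

For $\rho=\pi/2$, stability and Theorem \ref{thm:BES} improve the exponent $p_0$.

\begin{proposition}\label{prop:Lp}
Let $u:\Omega\to\Bc_{\pi/2}(o)$ be minimizing, and let $q\ge1$ satisfy
\begin{equation}\label{eq:q}
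\frac1{q^2}\Big(2q-1+\frac1{N-1}\Big)>1-\frac1n .
\end{equation}
Then $|\dd u|\in L^{2q+2}_{\rm loc}$. In particular $|\dd u|\in L^p_{\rm loc}$ for all $p<p_N$, and for all $p<6$ if $N=6$ and $n\le5$.
\end{proposition}

\begin{proof}
Fix concentric balls with $B_{4r}\Subset\Omega$ and $4r\le r_0$.

\emph{Step 1: an a priori bound.} Suppose that $u$ is minimizing and locally Lipschitz in $B_{2r}$. Let $w=|\dd u|$, $W=w^q$ and $\eta\in\Lip_c(B_{2r})$. Test \eqref{eq:BES} with $w^{2q-1}\eta^2$, and use $e_u-w^2\le(1-\frac1n)e_u$:
\[
\frac{2q-1+\frac1{N-1}}{q^2}\int\eta^2|\nabla W|^2\le\Big(1-\frac1n\Big)\int e_uW^2\eta^2+\int\Big(|K|W^2\eta^2+\frac2qW|\eta||\nabla W||\nabla\eta|\Big).
\]
Combine this with \eqref{eq:stab} for $\varphi=W\eta$. By \eqref{eq:q} the terms containing $\nabla W$ can be absorbed, and
\[
\int w^{2q+2}\eta^2\le\int e_uW^2\eta^2\le C\int w^{2q}\big(|\nabla\eta|^2+|K|\eta^2\big).
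\]
Take $\eta$ to be the $(q+1)$-th power of a cut-off and use Young's inequality:
\begin{equation}\label{eq:apriori}
\fint_{B_r}|\dd u|^{2q+2}\le Cr^{-2q-2},\qquad C=C(K,N,n,q).
\end{equation}

\emph{Step 2: approximation.} By Lemma \ref{lem:EL}, it remains to treat the case $\langle u,o\rangle=0$ a.e. Take $0\le\zeta\in\Lip_c(B_{3r})$ with $\zeta=1$ on $B_{2r}$. The map $\Pi(u+j^{-1}\zeta o)$ sends $B_{2r}$ into a closed ball about $o$ of radius less than $\pi/2$. Replace it in $B_{2r}$ by the solution of the Dirichlet problem with values in that ball, and call the result $u_j$. By Theorem \ref{thm:known} and Step 1, with that ball as target, $u_j$ satisfies \eqref{eq:apriori}. By \eqref{eq:varia},
\[
\int_{B_{4r}}e_{u_j}\le\int_{B_{4r}}e_u+o(1).
\]
By lower semicontinuity, it suffices to prove that $\psi_j:=\frac12|u-u_j|\to0$ in $L^2$ along a subsequence. Set
\[
M_j=\tfrac12u+\tfrac12u_j,\qquad a_j=\langle M_j,o\rangle\ge0,\qquad f_j=\sqrt{a_j^2+\psi_j^2},\qquad z_j=M_j+(f_j-a_j)o .
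\]
Since $|M_j|^2+\psi_j^2=1$, we have $|z_j|=1$. Also $\langle z_j,o\rangle=f_j\ge\psi_j$. Outside $B_{3r}$ we have $z_j=u$ and $f_j=0$. By \eqref{eq:push} and \eqref{eq:mid},
\[
e_{z_j}\le e_{M_j}-|\nabla a_j|^2+|\nabla f_j|^2\le e_{M_j}+|\nabla\psi_j|^2\le\tfrac12(e_u+e_{u_j}).
\]
A subsequence of $f_j$ converges weakly in $W^{1,2}$ and strongly in $L^2$ to some $f\ge0$. For $0\le\varphi\in\Lip_c(B_{4r})$, compare $u$ with $\Pi(z_j+t\varphi o)$ using \eqref{eq:varia}, whose denominator is at least $1$. Letting $j\to\infty$ gives
\[
0\le2t\int\nabla f\cdot\nabla\varphi+t^2\int|\nabla\varphi|^2\qquad\text{for small }t>0 .
\]
Thus $f$ is superharmonic in $B_{4r}$. It vanishes outside $B_{3r}$, so $f=0$ by the weak Harnack inequality. Hence $\psi_j\to0$.

Finally, if $n$ is replaced by $N$, then \eqref{eq:q} holds for $1\le q<(N+\sqrt{2N})/(N-1)$. If $N=6$ and $n=5$, it reads $(2q-1)(q-2)<0$. Decreasing $n$ only weakens the condition.
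\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hemi}]
Part (ii) follows from Lemma \ref{lem:EL}, Proposition \ref{prop:Lp} and the covering argument after \eqref{eq:singvol}. Part (iii) follows from (i) and Proposition \ref{prop:fed} with $N_0=6$. For (i) we may assume $N=6$. Suppose that $x\in\Sing u$.

\emph{Step 1: some tangent space at $x$ is a $6$-cone.} For every $p<6$ we have $\m(B_r(x))\le C_pr^p$ for small $r$. If $n\le5$, this follows from Proposition \ref{prop:Lp} and \eqref{eq:singvol}. If $n=6$, then $\m$ is a multiple of $\Hs^6$ by \cite{BGHZ23}, and $\m(B_r(x))\le Cr^6$ by \cite{DG18}.

Let $\vartheta(r)$ be the Bishop-Gromov ratio at $x$ for the parameters $(K,6)$. It is nonincreasing in $r$, and as $r\to0$ it grows more slowly than every negative power of $r$. Hence $\liminf_{r\to0}\vartheta(r/j)/\vartheta(jr)=1$ for each $j$. Choose $r_j\le j^{-2}$ for which this quotient is at most $1+1/j$. Along these scales we obtain an $\RCD(0,6)$ space in which the balls about the base point have measure $cr^6$. By \cite{DG16} it is a $6$-cone $C(\Z)$.

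Proposition \ref{prop:comp} and Lemma \ref{lem:homog} now give a minimizing map $v(r,z)=\bar v(z)$ on $C(\Z)$. It takes values in a closed ball of radius $\pi/2$ and is singular at the vertex. In particular it is not constant, so $\Z$ is not a point. Thus $\Z$ is a compact $\RCD(4,5)$ space.

\emph{Step 2: no such map exists.} The set $\Sing v$ is dilation invariant, and by (ii) its dimension is at most $6-p_6<1$. So it contains only the vertex, and $\bar v$ is Lipschitz. Use test functions $\eta(r)\varphi(z)$ in \eqref{eq:EL} and \eqref{eq:stab}. We find that $\bar v$ satisfies \eqref{eq:EL} on $\Z$. Since $\inf_\eta\int(\eta')^2r^5\de r/\int\eta^2r^3\de r=4$, we also find
\[
\int_\Z e_{\bar v}\varphi^2\le\int_\Z\big(|\nabla\varphi|^2+4\varphi^2\big)\qquad\text{for all }\varphi\in W^{1,2}(\Z).
\]
Inequality \eqref{eq:BES} was proved for Lipschitz solutions of \eqref{eq:EL}, so it holds on $\Z$ with $K=4$. Testing it with $w=|\dd\bar v|$ gives
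\[
\int_\Z\big(|\nabla w|^2+4w^2+w^4\big)\le\int_\Z e_{\bar v}w^2\le\int_\Z\big(|\nabla w|^2+4w^2\big).
\]
Hence $w=0$ and $v$ is constant, a contradiction. Therefore $\Sing u=\emptyset$.

\emph{Step 3: the estimate.} We claim that there is $c=c(K)>0$ such that, whenever $B_r(y)\Subset\Omega$ and $r\le r_0$, some $s\in[cr,r]$ satisfies $\E(y,s)\le\varepsilon$. Otherwise there are maps $u_j$ with $\E(y_j,s)>\varepsilon$ for all $s\in[r_j/j^2,r_j]$. Multiply distances by $j/r_j$ and apply Proposition \ref{prop:comp}. The limit is a minimizing map from an $\RCD(0,6)$ space into a closed ball of radius $\pi/2$, with $\E\ge\varepsilon$ at all scales about the base point. It is therefore singular, contradicting Steps 1 and 2.

By Theorem \ref{thm:partial}(i) on $B_s(y)$, we get $|\dd u|\le C/r$ a.e.\ near every $y\in B_r(x)$.
\end{proof}

\end{document}
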